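# The sharp Hardy uncertainty principle for magnetic Schrödinger evolutions in variable geometry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove uniqueness from Gaussian decay at two times, under Hardy's sharp condition $16\alpha\beta T^2>1$, for Schrödinger equations with a variable metric and a magnetic field. For time-independent potentials we need no smallness, non-trapping or product structure. The proof works in every dimension, and also on manifolds with conic or hyperbolic ends. Under a convexity assumption we allow arbitrary bounded complex time-dependent potentials, provided the solution has all polynomial moments. A counterexample shows that no fixed number of moments suffices.

## 1. Introduction

Consider
$$\partial_tu=i(L+V)u\quad\text{on }[0,T],\qquad L=\sum_{j,l}(\partial_j-iA_j)\,G_{jl}\,(\partial_l-iA_l),\tag{1.1}$$
with magnetic field $B_{jl}=\partial_jA_l-\partial_lA_j$. Solutions are understood in the sense of Duhamel's formula. For the free equation, Hardy's theorem [9] shows that $u\equiv0$ if
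$$e^{\alpha|x|^2}u(0),\quad e^{\beta|x|^2}u(T)\in L^2\tag{1.2}$$
and $16\alpha\beta T^2>1$. Throughout, $\alpha,\beta>0$.

### Previous results

* Escauriaza, Kenig, Ponce and Vega [4, 5] reached the sharp threshold for $G=I$, $A=0$. Their bounded potential is either $V_1(x)+V_2(t,x)$, with $V_1$ real and $V_2$ of Gaussian decay, or satisfies $\|V\|_{L^1_tL^\infty(|x|>R)}\to0$.
* Cassano and Fanelli [2], improving [1], reached it for $G=I$, $d\ge3$ and $x^\top B$ bounded, assuming $\xi^\top B\equiv0$ for a fixed $\xi\neq0$. This excludes every nonzero planar field, and they ask what happens without it.
* For variable $G$ and $A=0$, Federico, Li and Yu [7] needed smallness and cubic exponential decay. For product metrics they needed a large Gaussian rate.
* Fanelli, Song, Wang, Zheng and Zhou [6, Theorem 1.3] proved uniqueness under decay $e^{-\sigma|x|^{2+\vartheta}}$, $\vartheta>0$. They assume that $\langle x\rangle^3\sum_{j=1}^3|\partial^jG|$ is small, that $A$ and $(Gx)^\top B$ are bounded, and that $V(x)$ is real and bounded. For product metrics with variation $\varepsilon_0$ and $|e_1^\top B|\le\varepsilon_1$, both small, [6, Theorem 1.4] treats $T=1$ and $\alpha=\beta>\frac12+\frac N8(\varepsilon_0+\varepsilon_1)$, with $N=N(d)$. The sharp value is $\frac14$.
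* Miao, Song and Zhou [12] subsequently treated hyperbolic space for $A=0$, $T=1$ and $\alpha=\beta>\frac12$. For asymptotically hyperbolic metrics they needed decay $e^{-\sigma r^2\log r}$.

### New results

**Theorem 1.** *Let $d\ge1$. Let $G\in C^2(\mathbb R^d)$ be real symmetric, bounded and uniformly positive. Let $A\in C^1(\mathbb R^d;\mathbb R^d)$ and $V\in L^\infty(\mathbb R^d;\mathbb C)$. Assume*
$$|x||\partial G|+|\partial^2G|+|x|^{-1}|(Gx)^\top B|\longrightarrow0\qquad(|x|\to\infty),$$
*and put $\kappa=\liminf_{|x|\to\infty}x\cdot Gx/|x|^2$. If $u\in C([0,T];L^2)$ satisfies (1.1) and (1.2) with $16\kappa^2\alpha\beta T^2>1$, then $u\equiv0$.*

This contains [6, Theorem 1.3]. The metric is arbitrary on compact sets. If $G\to I$, the constant is Hardy's. Every magnetic field tending to zero is allowed, including in dimension two.

Theorem 1 is a case of a geometric statement. Let $M$ be a connected noncompact manifold without boundary. Equip it with a $C^2$ Riemannian metric $g$, a measure $\mu$ with positive $C^2$ density, and a real $C^1$ one-form $A$. Put
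$$D=\nabla-iA,\qquad B=dA,\qquad\Delta=\operatorname{div}_\mu\nabla .$$
Let $L=-D^*D$ be the self-adjoint operator on $L^2(\mu)$ with form domain $H^1_A=\{v\in L^2:Dv\in L^2\}$. For $M=\mathbb R^d$, $g=G^{-1}$ and Lebesgue measure, this is the operator in (1.1).

**Hypothesis (H).** There is a smooth proper function $r:M\to[1,\infty)$ with the following properties. Here $Q=\frac12\nabla^2(r^2)$, and limits are taken as $r\to\infty$.

* **(H1)** $\Lambda:=\sup|\nabla r|<\infty$ and $\liminf|\nabla r|\ge1$.
* **(H2)** Outside a compact set, $Q\ge c_0g$ for some $c_0>0$, and $Q\ge(1-o(1))\,dr^2$.
* **(H3)** $|\Delta r|+\big|\nabla|\nabla r|^2\big|=o(r)$ and $|\nabla\Delta r|+|B(\nabla r,\cdot)|=o(1)$.

The decay assumption becomes
$$e^{\alpha r^2}u(0),\quad e^{\beta r^2}u(T)\in L^2,\qquad16\alpha\beta T^2>1.\tag{1.3}$$

**Theorem 2.** *Assume (H), and let $V\in L^\infty(M;\mathbb C)$. Every solution $u\in C([0,T];L^2)$ of (1.1) satisfying (1.3) is zero.*

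For time-dependent potentials we work, as in [6, Theorem 1.4], in the energy class
$$\mathcal E=C([0,T];L^2)\cap L^2(0,T;H^1_A).$$
We use the moment condition
$$\sqrt{t(T-t)}\;r^N(|u|+|Du|)\in L^2([0,T]\times M)\quad\text{for every }N.\tag{M}$$

**Theorem 3.** *Assume (H), and assume that $M$ carries a smooth function $\Psi$ with positive definite Hessian. Let $V\in L^\infty([0,T]\times M;\mathbb C)$, and let $u\in\mathcal E$ satisfy (1.1) and (1.3). Then $u\equiv0$ in each of the following cases:*

* **(a)** *$V=V_1(x)+V_2(t,x)$, where $V_1$ is bounded and $r^NV_2$ is bounded for every $N$;*
* **(b)** *$u$ satisfies* (M);
* **(c)** *$M=\mathbb R^d$ with Lebesgue measure, $G$, $G^{-1}$ and $A$ are bounded, $r\asymp\langle x\rangle$, and $u\in L^\infty(0,T;H^k)$ for every $k$.*

Cases (b) and (c) assume only that $V$ is bounded. The words "for every" in them cannot be dropped.

**Theorem 4.** *For all $d,k\ge1$ there are $V\in L^\infty([0,1]\times\mathbb R^d;\mathbb C)$ and a nonzero solution $u\in C([0,1];H^k)$ of $\partial_tu=i(\Delta+V)u$, with the Euclidean Laplacian, such that $\langle x\rangle^k(|u|+|\nabla u|)\in L^\infty_tL^2_x$ and both $u(0)$ and $u(1)$ have compact support.*

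By Section 2, Theorem 3(a) lowers the threshold of [6, Theorem 1.4] to $\frac14$ and removes its condition on $e_1^\top B$. Theorem 2 lowers the hyperbolic threshold of [12] to $\frac14$. To my knowledge, Theorems 3(b), 3(c) and 4 are new even for $G=I$, $A=0$. The flat results [2, 5] also cover time-dependent potentials for solutions that are merely in $C([0,T];L^2)$, which Theorem 3 does not. We do not treat the heat equation.

**Sharpness.** Put $z=T/2+i(t-T/2)$. The free solution $z^{-d/2}e^{-|x|^2/4z}$ has modulus $Ce^{-|x|^2/4T}$ at $t=0,T$, so the constant $16$ is optimal. Equality cannot be allowed in Theorem 3 [5, Theorem 2], even for real compactly supported $V$ [8].

The magnetic condition $o(1)$ in (H3) cannot be relaxed to $O(1)$. For $A=\frac b2(-x_2,x_1)$ on $\mathbb R^2$, the solution $e^{-ibt-b|x|^2/4}$ satisfies (1.3) for suitable $\alpha,\beta$ whenever $bT>1$.

**Method.** The commutator framework, the use of heat regularization and the Gaussian profiles below come from [4, 5]. The covariant commutator formula appears in [1, 6]. The sharp arguments in [2, 5] move the centre of a Gaussian weight, which is what requires a distinguished direction. We use only radial weights, and deform one profile into another slowly in the variable $\log r$. The last step uses the power $r^{4/3}$, as in [6], with a different scaling of the time weight.

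## 2. Examples satisfying (H)

In each example, $r$ is modified on a compact set so that it is smooth and at least $1$. On $\mathbb R^d$ write $\omega=x/|x|$. If $\Gamma$ denotes the Christoffel symbols of $g=G^{-1}$, then
$$\tfrac12\nabla^2|x|^2=I+e,\quad e_{jl}=-\Gamma^n_{jl}x_n,\qquad\big|\nabla|x|\big|^2=\omega\cdot G\omega,\qquad\Delta|x|=\partial_j(G_{jl}\omega_l).\tag{2.1}$$

**The setting of Theorem 1.** Take $r=|x|/\sqrt\kappa$. Then (H1) holds. Since $|e|\le C|x||\partial G|\to0$ and $\omega\otimes\omega\le I$, so does (H2). Moreover $\Delta r$ and $\nabla|\nabla r|^2$ are bounded, $\nabla r=G\omega/\sqrt\kappa$, and
$$|\nabla\Delta r|\le C\big(|\partial^2G|+|x|^{-1}|\partial G|+|x|^{-2}\big).$$
This gives (H3). Thus **Theorem 2 implies Theorem 1**.

**The product metrics of [6].** Let $G=\operatorname{diag}(1,G'(x'))$, where $G'\ge I$ is bounded and $\langle x'\rangle^3(|\partial G'|+|\partial^2G'|)$ is small. Assume $(Gx)^\top B=o(|x|)$, and take $r=|x|$. Then (H1) holds.

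The matrix $e$ acts only on the $x'$ components, and $|e|\le\frac12\langle x'\rangle^{-2}$. Hence $\Psi=|x|^2$ has positive definite Hessian, $Q\geq\frac12I$, and
$$\omega\cdot(I+e)^{-1}\omega\le1+2|e||\omega'|^2\le1+|x|^{-2}.$$
By Cauchy–Schwarz, $dr^2\le(1+|x|^{-2})Q$, which proves (H2). Condition (H3) follows as before, because the second derivatives of $G'$ in $\nabla\Delta r$ are multiplied by $\omega'=x'/|x|$.

**Other geometries.** Let $\mu$ be the Riemannian volume and assume $|B(\nabla r,\cdot)|\to0$.

Suppose that $g=dr^2+w(r)^2h$ outside a compact set, with compact cross-section. Then
$$Q=dr^2+\frac{rw'}w(g-dr^2),\qquad\Delta r=(d-1)\frac{w'}w.$$
So (H) holds if $\liminf rw'/w>0$ and $(w'/w)'\to0$. This includes conic ends and hyperbolic space.

On a smooth Cartan–Hadamard manifold, the distance $r$ from a point satisfies $Q\ge g$ by Hessian comparison. There (H) holds as soon as $|\nabla\Delta r|\to0$.

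## 3. Estimates with radial weights

Assume (H) in Sections 3–6. Constants may depend on $M,g,\mu,A,r$ and $T$. The symbols $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(M)$, and a dot denotes the complex bilinear extension of the metric. Put $P=\partial_t-iL$.

### 3.1. The commutator identity

For a smooth real function $\phi(t,x)$,
$$P_\phi:=e^\phi Pe^{-\phi}=\partial_t-S-i(L+|\nabla\phi|^2),\qquad S=\phi_t-iY,\qquad Y=2\nabla\phi\cdot D+\Delta\phi.$$
The operator $S$ is symmetric.

**Lemma 5.** *For $f\in C_c^\infty([0,T]\times M)$,*
$$\frac d{dt}\|f\|^2=2\langle Sf,f\rangle+2\operatorname{Re}\langle P_\phi f,f\rangle,\tag{3.1}$$
$$\frac d{dt}\langle Sf,f\rangle\ge\mathcal C(f)+\|Sf\|^2-\|P_\phi f\|^2.\tag{3.2}$$
*Here*
$$\mathcal C(f)=\int\Big\{4\nabla^2\phi(Df,\overline{Df})+4\operatorname{Im}(\bar f\,\nabla\phi_t\cdot Df)+\big[\phi_{tt}+4\nabla^2\phi(\nabla\phi,\nabla\phi)\big]|f|^2+\mathrm{Err}\Big\}\,d\mu,\tag{3.3}$$
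*with $|\mathrm{Err}|\le\big(4|B(\nabla\phi,\cdot)|+2|\nabla\Delta\phi|\big)|f||Df|$.*

*Proof.* Substitute $f_t=Sf+i(L+|\nabla\phi|^2)f+P_\phi f$. This gives (3.1) and
$$\frac d{dt}\langle Sf,f\rangle=\mathcal C(f)+2\|Sf\|^2+2\operatorname{Re}\langle P_\phi f,Sf\rangle,$$
hence (3.2), where
$$\mathcal C(f)=\langle S_tf,f\rangle+2\operatorname{Re}\langle iLf,\phi_tf\rangle-2\operatorname{Re}\langle|\nabla\phi|^2f,Yf\rangle+2\operatorname{Re}\langle DYf,Df\rangle.$$
The first two terms each contribute $2\operatorname{Im}\int\bar f\,\nabla\phi_t\cdot Df$, and the first also contributes $\int\phi_{tt}|f|^2$. Since $\operatorname{Re}(\bar fYf)=\operatorname{div}_\mu(|f|^2\nabla\phi)$, the third equals $4\int\nabla^2\phi(\nabla\phi,\nabla\phi)|f|^2$.

For the fourth term, use
$$D_jYf=2(\nabla_j\nabla^l\phi)D_lf+2\nabla^l\phi\,(D_lD_jf-iB_{jl}f)+\Delta\phi\,D_jf+f\nabla_j\Delta\phi.$$
Pair this with $2\overline{Df}$ and take real parts. The terms containing $D_lD_jf$ and $\Delta\phi\,D_jf$ add up to $2\operatorname{div}_\mu(|Df|^2\nabla\phi)$, whose integral is zero. The remaining terms are the Hessian term and $\mathrm{Err}$. ∎

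**Approximation.** Suppose that $v\in\mathcal E$ has compact support and $Pv\in L^2_{t,x}$. Then there are smooth $v_j$, supported in any given neighbourhood of that support, with $v_j\to v$ in $\mathcal E$ and $Pv_j\to Pv$ in $L^2_{t,x}$.

To see this, localize to charts and mollify in $x$. By Friedrichs' lemma [10, §17.1], the commutator of the mollifier with $L$ tends to zero strongly from compactly supported $H^1$ functions to $L^2$. The mollified functions lie in $H^1_tH^2_x$, where smooth functions are dense. We use this to extend integrated inequalities to such $v$.

### 3.2. Coercivity

Let $\phi=\phi(t,r)$ with $\phi_r>0$, and write
$$k=\phi_r/r,\qquad\tau=r\phi_r=kr^2.$$
Then
$$\nabla^2\phi=kQ+(\phi_{rr}-k)\,dr^2,\qquad\Delta\phi=\phi_{rr}|\nabla r|^2+\phi_r\Delta r.\tag{3.4}$$
Suppose that $|\phi_{rr}|+r|\phi_{rrr}|\le Kk$. By (H1) and (H3), $|\nabla\Delta\phi|+|B(\nabla\phi,\cdot)|=o(kr)$, and
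$$|\Delta\phi|\le o(1)\,\tau,\qquad|\mathrm{Err}|\le o(1)\,\big(k|Df|^2+\tau|f|^2\big).\tag{3.5}$$
The factors $o(1)$ depend on $\phi$ only through $K$.

Call a smooth $\phi$ on $[0,T]\times[1,\infty)$ **$K$-admissible** if
$$0\le\phi\le Kr^2,\qquad0<\tau\le Kr^2,\qquad|\phi_t|+r|\phi_{tr}|+r^2|\phi_{rr}|+r^3|\phi_{rrr}|\le K\tau,\tag{3.6}$$
and, for all $p\in[1,\Lambda^4]$,
$$\Pi_p(\phi):=\phi_{tt}-2\frac{\phi_t}{\phi_r}\phi_{tr}+\frac{\phi_t^2}{\phi_r^2}\phi_{rr}+4p\,\phi_r^2\phi_{rr}\ge\frac\tau K.\tag{3.7}$$
An admissible weight need not be convex in $r$.

**Lemma 6.** *For each $K$ there are $R_0,\tau_0,c>0$ with the following property. If $\phi$ is $K$-admissible and $f\in C_c^\infty$ is supported where $r\ge R_0$ and $\tau\ge\tau_0$, then*
$$\mathcal C(f)+\|Sf\|^2\ge c\int\tau\big(|f|^2+r^{-2}|Df|^2\big).$$

*Proof.* Let $0<\delta<\frac12$. Constants $C$ below depend on $K$ but not on $\delta$. For large $r$, (H2) gives $Q\ge\delta c_0g+(1-2\delta)dr^2$. Hence
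$$\nabla^2\phi\ge\delta c_0k\,g+(\phi_{rr}-2\delta k)\,dr^2.$$
Put $p=\max(1,|\nabla r|^4)$. For large $r$ we have $\big|p-|\nabla r|^4\big|\le\delta$. Since $|\phi_{rr}|\le Kk$ and $k\phi_r^2=k^2\tau\le K^2\tau$,
$$4\nabla^2\phi(\nabla\phi,\nabla\phi)\ge4p\,\phi_r^2\phi_{rr}-C\delta\tau.$$

Set $X=-i\nabla r\cdot Df$ and $Z=Sf+i(\Delta\phi)f$, so that $2\phi_rX=Z-\phi_tf$. The sum of the first two terms of the integrand in (3.3) is at least
$$4\delta c_0k|Df|^2+4(\phi_{rr}-2\delta k)|X|^2+4\phi_{tr}\operatorname{Re}(\bar fX).$$
By (3.6), $k|X|^2\le C(\tau|f|^2+|Z|^2/\tau)$ and
$$4\phi_{rr}|X|^2+4\phi_{tr}\operatorname{Re}(\bar fX)\ge\Big(\frac{\phi_t^2}{\phi_r^2}\phi_{rr}-2\frac{\phi_t}{\phi_r}\phi_{tr}\Big)|f|^2-C|f||Z|-C\frac{|Z|^2}\tau.$$
Therefore the whole integrand is at least
$$4\delta c_0k|Df|^2+(\Pi_p-C\delta\tau)|f|^2-\frac C{\delta\tau}|Z|^2-|\mathrm{Err}|.$$
Fix $\delta$ with $C\delta\le1/(2K)$. By (3.5),
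$$|Z|^2/\tau\le2|Sf|^2/\tau+o(1)\,\tau|f|^2.$$
Choose $R_0$ so large that this $o(1)$ term and $\mathrm{Err}$ are absorbed, and take $\tau_0=2C/\delta$. ∎

### 3.3. An estimate from the two endpoints

Define
$$[u]_\phi^2=\int_0^T\!\!\int_Mt(T-t)\,e^{2\phi}\big(|u|^2+r^{-2}|Du|^2\big).$$

**Proposition 7.** *For all $K,m$ there is $\tau_1$ with the following property. Let $\phi$ be $K$-admissible, with $\tau\ge\tau_1$ for $r\ge R$. Let $u\in\mathcal E$ solve $Pu=iVu+F$ with $\|V\|_\infty\le m$. If $[u]_{6\phi}<\infty$, then*
$$[u]_\phi\le C\Big(\|e^{\phi(0)}u(0)\|+\|e^{\phi(T)}u(T)\|+\|e^{2\phi}F\|_{L^2_{t,x}}+\|u\|_{L^2_tH^1_A}\Big),\tag{3.8}$$
*where $C=C(K,m,R)$. In particular, $C$ does not depend on $[u]_{6\phi}$.*

*Proof.* We may assume that $R\ge R_0$ and that the right side is finite. Take $\tau_1\ge\tau_0$ with $c\tau_1\ge2m^2+1$. Put $\nu=2m+1$ and
$$\theta(t)=\cosh(\nu T/2)-\cosh\big(\nu(t-T/2)\big).$$
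Then $\theta\asymp t(T-t)$ and $\theta''\le-\nu|\theta'|$.

Let $v$ be smooth and compactly supported in $[0,T]\times\{r>R\}$. Put $f=e^\phi v$ and $F_0=e^\phi(P-iV)v$, so that $P_\phi f=iVf+F_0$. Multiply (3.2) by $\theta$, integrate, and use Lemma 6:
$$c\tau_1\iint\theta\big(|f|^2+r^{-2}|Df|^2\big)\le\int\theta\big(2m^2\|f\|^2+2\|F_0\|^2\big)-\int\theta'\langle Sf,f\rangle.$$
By (3.1),
$$-\int\theta'\langle Sf,f\rangle=-\tfrac12\big[\theta'\|f\|^2\big]_0^T+\tfrac12\int\theta''\|f\|^2+\int\theta'\operatorname{Re}\langle iVf+F_0,f\rangle.$$
The term with $\theta''$ absorbs the term with $V$. Also $r^{-1}e^\phi|Dv|\le r^{-1}|Df|+K\Lambda|f|$. Thus
$$[v]_\phi^2\le C\Big(\|f(0)\|^2+\|f(T)\|^2+\int\theta\|F_0\|^2+\int|\langle F_0,f\rangle|\Big).\tag{3.9}$$

By approximation, (3.9) applies to $v=\chi(r)\zeta(r/\rho)u$. Here $\chi$ and $\zeta$ are smooth cutoffs: $\chi=0$ for $r\le R+1$, $\chi=1$ for $r\ge R+2$, $\zeta=1$ on $[0,1]$, and $\zeta=0$ on $[2,\infty)$. By (H1) and (H3), uniformly for large $\rho$,
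$$|F_0|\le e^\phi|F|+Ce^\phi\big(|u|+r^{-1}|Du|\big)\big(1_{r\le R+2}+1_{r\ge\rho}\big).$$

The contributions of $\{r\ge\rho\}$ to (3.9) tend to zero as $\rho\to\infty$. For the term carrying $\theta$, this follows from $[u]_\phi<\infty$. For the last term, it follows from $|u|+|Du|\in L^2_{t,x}$ and Hölder's inequality:
$$\iint e^{4\phi}|u|^2\le\Big(\iint\theta e^{12\phi}|u|^2\Big)^{1/3}\Big(\iint\theta^{-1/2}|u|^2\Big)^{2/3}<\infty.$$
The contribution of $F$ is at most $C\iint(e^{4\phi}|F|^2+|u|^2)$. On $\{r\le R+2\}$ we have $\phi\le K(R+2)^2$, so all space-time integrals over this set are bounded by $C\|u\|^2_{L^2_tH^1_A}$. This proves (3.8). ∎

### 3.4. Weights of logarithmic growth

Suppose that $\phi$ is a function of $r/y(t)$, with $y>0$. Differentiating twice along the level curves $r=\mathrm{const}\cdot y(t)$ gives
$$\frac{\Pi_p(\phi)}\tau=-\frac{y''}y+4p\,k\,\phi_{rr}.\tag{3.10}$$
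Fix $b\ge\max(2\Lambda,\alpha^{-1/2},\beta^{-1/2})$ and define
$$w(t)=b\big(1+t(T-t)\big),\qquad s=\frac{r^2}{w(t)^2},\qquad\phi_n=n\log\Big(1+\frac sn\Big)\quad(n\ge1).\tag{3.11}$$

These weights are $K$-admissible with $K$ independent of $n$. Indeed,
$$\tau=\frac{2ns}{n+s}\ge\min(n,s),\qquad k=\frac{2n}{w^2(n+s)},\qquad\phi_{rr}=k\,\frac{n-s}{n+s}.$$
Thus $|k\phi_{rr}|\le4w^{-4}$. Since $-w^3w''\ge2b^4\ge32\Lambda^4$, formula (3.10) gives $\Pi_p/\tau\ge16\Lambda^4w^{-4}$. This proves (3.7).

For (3.6), write $\phi_n=n\,h(2\log r-2\log w-\log n)$ with $h(z)=\log(1+e^z)$, and note that $|h''|,|h'''|\le h'$.

Since $\tau\ge\min(n,s)$, the weights $\phi_n$ with $n\ge\tau_1$ meet the requirements of Proposition 7 with one common $R$.

## 4. From moments to arbitrarily fast Gaussian decay

**Proposition 8.** *Let $V\in L^\infty([0,T]\times M)$, and let $u\in\mathcal E$ satisfy (1.1), (1.3) and* (M). *There is a nondegenerate compact interval $J\subset(0,T)$ such that*
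$$\int_J\int_Me^{\gamma r^2}\big(|u|^2+|Du|^2\big)<\infty\qquad\text{for every }\gamma>0.\tag{4.1}$$

*Proof.* **Step 1: some Gaussian decay.** For fixed $n$ we have $e^{\phi_n}\asymp r^{2n}$, so (M) gives $[u]_{6\phi_n}<\infty$. Also $\phi_n(0)\le\alpha r^2$ and $\phi_n(T)\le\beta r^2$. By Proposition 7, $[u]_{\phi_n}$ stays bounded as $n\to\infty$. Fatou's lemma yields
$$[u]_{r^2/w^2}<\infty.\tag{4.2}$$

**Step 2: a family of profiles.** Put $\ell_0=(1-t/T)/\sqrt\alpha$ and $\ell_1=t/(T\sqrt\beta)$. For $\sigma>0$ define
$$y_\sigma^2=\frac\sigma2(\ell_0+\ell_1)^2+\frac1{2\sigma}(\ell_0-\ell_1)^2,\qquad a_\sigma=y_\sigma^{-2}.$$
Since $\sigma+\sigma^{-1}\ge2$,
$$a_\sigma(0)\le\alpha,\qquad a_\sigma(T)\le\beta.\tag{4.3}$$
If $y^2=q_1^2+q_2^2$ with $q_1,q_2$ affine, then $y^3y''=(q_1q_2'-q_1'q_2)^2$. Hence $y_\sigma^3y_\sigma''=(\alpha\beta T^2)^{-1}$. For $\phi=a_\sigma r^2$ and $p\ge1$, formula (3.10) becomes
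$$\frac{\Pi_p(\phi)}\tau=\Big(16p-\frac1{\alpha\beta T^2}\Big)a_\sigma^2>0.\tag{4.4}$$
This is where Hardy's condition enters.

**Step 3: slow deformation.** We claim that
$$[u]_{a_\sigma r^2}<\infty\qquad\text{for every }\sigma>0.\tag{4.5}$$
Fix $\sigma_0>0$. As $\sigma\to\infty$, $a_\sigma\to0$ uniformly on $[0,T]$. So we can choose $\sigma_1>\sigma_0$ with $6a_{\sigma_1}\le w^{-2}$. Let $\varsigma:\mathbb R\to[\sigma_0,\sigma_1]$ be smooth, equal to $\sigma_0$ on $(-\infty,0]$ and to $\sigma_1$ on $[1,\infty)$. For $0<\delta<1$ and $j\in\mathbb N$, set
$$\phi^{(j)}(t,r)=a_{\varsigma(\delta\log r-j)}(t)\,r^2.$$

For $i\le2$ and $l\le3$, the quantity $r^l\partial_r^l\partial_t^i\phi^{(j)}$ differs by $O(\delta r^2)$ from the same quantity computed with $\sigma=\varsigma(\delta\log r-j)$ frozen. This is uniform in $j,t,r$, because $a_\sigma(t)$ is smooth and positive on the compact set $[\sigma_0,\sigma_1]\times[0,T]$. Consequently
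$$\tau=\big(2a_\sigma+O(\delta)\big)r^2,\qquad\frac{\Pi_p(\phi^{(j)})}\tau=\Big(16p-\frac1{\alpha\beta T^2}\Big)a_\sigma^2+O(\delta).$$
Fix $\delta$ small. Then all the weights $\phi^{(j)}$ meet the requirements of Proposition 7 with the same $K$ and $R$.

For each $j$ we have $\phi^{(j)}=a_{\sigma_1}r^2$ outside a compact set. Hence $[u]_{6\phi^{(j)}}<\infty$ by (4.2). By (3.8) and (4.3), $[u]_{\phi^{(j)}}$ is bounded independently of $j$. Since $\phi^{(j)}\to a_{\sigma_0}r^2$ pointwise, Fatou's lemma proves (4.5).

**Step 4: focusing.** At the time
$$t_*=\frac{T\sqrt\beta}{\sqrt\alpha+\sqrt\beta}$$
we have $\ell_0=\ell_1$, so $a_\sigma(t_*)\to\infty$ as $\sigma\to0$. By (4.5), for every $\gamma$ the integrand in (4.1) is integrable over some time neighbourhood of $t_*$.

The same argument applies with $\alpha$ replaced by any $\alpha'\in[\alpha_1,\alpha]$, where $\alpha_1<\alpha$ and $16\alpha_1\beta T^2>1$. The corresponding times $t_*$ fill a nondegenerate compact interval $J\subset(0,T)$. For each $\gamma$, a finite covering of $J$ gives (4.1). ∎

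## 5. Vanishing near infinity

We first record a consequence of (3.2). Let $\phi$ depend on a parameter $\lambda$. Suppose that, for large $\lambda$, we have $\mathcal C(f)\ge c\lambda^3\|f\|^2$ for all $f$ compactly supported in an open set $\Omega\subset M$. Integrating (3.2) in time and absorbing the bounded potential gives, for large $\lambda$,
$$\lambda^3\iint e^{2\phi}|v|^2\le C\iint e^{2\phi}|(P-iV)v|^2.\tag{5.1}$$
This holds for all $v\in\mathcal E$ compactly supported in $(0,T)\times\Omega$ with $Pv\in L^2_{t,x}$.

**Proposition 9.** *Under the hypotheses of Proposition 8, $u=0$ on $J'\times\{r\ge R_2\}$ for some nondegenerate compact interval $J'\subset(0,T)$ and some $R_2$.*

*Proof.* Take $J'$ in the interior of $J$. Choose $\eta\in C_c^\infty(\operatorname{int}J)$ equal to $1$ near $J'$. Choose a smooth $\psi:\mathbb R\to[0,1]$ with $\psi=0$ on $J'$ and $\psi=1$ on $\operatorname{supp}\eta'$. For $\lambda\ge1$ set
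$$\phi=r^2+\lambda r^{4/3}-\varepsilon\lambda^3\psi(t).$$
Here $k=2+\frac43\lambda r^{-2/3}$, so $k\ge2$ and $k^3r^2\ge\lambda^3$. Also $|\phi_{rr}|+r|\phi_{rrr}|\le2k$, so (3.5) holds uniformly in $\lambda$. By (3.4) and (H2), for large $r$,
$$\nabla^2\phi\ge k\big(Q-\tfrac23dr^2\big)\ge\tfrac14kQ\ge\tfrac14c_0k\,g.$$
Since $\nabla\phi_t=0$, there is $R_1$, independent of $\lambda$ and $\varepsilon$, such that
$$\mathcal C(f)\ge\int\Big(\tfrac14c_0k^3r^2-\varepsilon\lambda^3\|\psi''\|_\infty\Big)|f|^2$$
for $f$ supported in $\Omega=\{r>R_1\}$. Fix $\varepsilon>0$ small. Then (5.1) holds.

Put $R_2=R_1+1$. Let $\chi(r)$ be a cutoff supported in $r>R_1$ and equal to $1$ for $r\ge R_2$. Apply (5.1) to $v=\eta(t)\chi(r)\zeta(r/\rho)u$. For fixed $\lambda$ we have $\phi\le(1+\lambda)r^2$, so (4.1) allows us to let $\rho\to\infty$. Two error terms remain.

* On $\operatorname{supp}\eta'$, we have $\phi\le(1+\varepsilon^{-1/2})r^2$ for every $\lambda$. Indeed, $\lambda r^{4/3}-\varepsilon\lambda^3$ is positive only if $\lambda<\varepsilon^{-1/2}r^{2/3}$. By (4.1), this error is bounded independently of $\lambda$.
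* On $\operatorname{supp}\nabla\chi$, we have $\phi\le R_2^2+\lambda R_2^{4/3}$.

On $J'\times\{r\ge R_2\}$ we have $\phi\ge\lambda R_2^{4/3}$. Therefore
$$\lambda^3e^{2\lambda R_2^{4/3}}\int_{J'}\int_{r\ge R_2}|u|^2\le C+Ce^{2\lambda R_2^{4/3}}.$$
Let $\lambda\to\infty$. ∎

## 6. Proofs of Theorems 2 and 3

### 6.1. Heat regularization

Let $H=L+V_1$, where $V_1\in L^\infty(M;\mathbb C)$ and $m=\|V_1\|_\infty$. By the Dyson series, $e^{zH}$ is a strongly continuous semigroup on $\operatorname{Re}z\ge0$. It is holomorphic in the interior, and $\|e^{zH}\|\le e^{m|z|}$.

**Lemma 10.**

1. *For every $N$, $\|r^Ne^{zH}v\|+\|r^NDe^{zH}v\|\le C\|r^Nv\|$, locally uniformly in $\operatorname{Re}z>0$.*
2. *The operators $e^{\epsilon H}$, $0<\epsilon\le1$, are uniformly bounded on $H^1_A$ and on each space $r^{-N}L^2$.*
3. *If $e^{\alpha r^2}v\in L^2$, then $e^{\alpha'r^2}e^{\epsilon H}v\in L^2$ for every $\alpha'<\alpha/(1+4\alpha\Lambda^2\epsilon)$.*

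*Proof.* We use Davies' method [3]. Let $h$ be real, bounded and Lipschitz, with $|\nabla h|\le b$, and put $f(s)=e^he^{szH}v$. Integration by parts gives
$$\tfrac12\frac d{ds}\|f\|^2\le\operatorname{Re}z\,\big(b^2\|f\|^2-\|Df\|^2\big)+2b|\operatorname{Im}z|\,\|f\|\|Df\|+m|z|\|f\|^2.$$
Maximize over $\|Df\|$ and apply Gronwall's inequality:
$$\|e^he^{zH}v\|\le\exp\Big(m|z|+\frac{b^2|z|^2}{\operatorname{Re}z}\Big)\|e^hv\|.\tag{6.1}$$
By truncation, this extends to unbounded Lipschitz $h\ge0$.

Taking $h=N\log r$ proves the weighted bounds without derivatives in 1 and 2. Cauchy's formula gives the same locally uniform bound for $He^{zH}=\partial_ze^{zH}$. Testing $Hf$ against $\min(r,\rho)^{2N}f$ and letting $\rho\to\infty$ gives
$$\|r^NDf\|\le C\big(\|r^Nf\|+\|r^NHf\|\big).$$
This completes 1.

The $H^1_A$ bound in 2 follows from
$$e^{\epsilon H}=e^{\epsilon L}+\int_0^\epsilon e^{(\epsilon-s)L}V_1e^{sH}\,ds,$$
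because $e^{sL}$ is a contraction on $H^1_A$ and $\|De^{sL}\|\le s^{-1/2}$.

For 3, take $h=\lambda r$ in (6.1), use $\lambda r\le\alpha r^2+\lambda^2/(4\alpha)$, and optimize in $\lambda$. This gives
$$\|1_{r\ge\rho}\,e^{\epsilon H}v\|\le C\exp\Big(-\frac{\alpha\rho^2}{1+4\alpha\Lambda^2\epsilon}\Big).$$
Now sum over unit shells. ∎

### 6.2. Proof of Theorem 2

Let $H=L+V$ and $u_0=u(0)$. The function $u^\epsilon(t)=e^{(\epsilon+it)H}u_0$ solves the same equation as $u$. By Lemma 10, it lies in $\mathcal E$ and satisfies (M). For a fixed small $\epsilon$, it also satisfies (1.3) with slightly smaller $\alpha$ and $\beta$.

By Proposition 9, the holomorphic function $z\mapsto1_{r>R_2}e^{zH}u_0$ vanishes on the segment $\epsilon+iJ'$. It therefore vanishes throughout $\operatorname{Re}z>0$. Differentiating at $z=1$ shows that every $H^je^Hu_0$ vanishes on $\{r>R_2\}$.

Cauchy's estimates give $\|H^je^H\|\le C2^jj!$. Hence
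$$U(s)=\sum_{j\ge0}\frac{(-1)^js^{2j}}{(2j)!}H^je^Hu_0$$
is an entire function with values in the domain of $H$. On $\mathbb R\times M$ it solves the elliptic equation
$$\partial_s^2U+LU+VU=0.$$
It belongs to $H^2_{\rm loc}$ and vanishes for $r>R_2$.

We now use classical elliptic unique continuation [10, §17.2]. Consider a second-order elliptic equation on a connected domain, with real locally Lipschitz principal coefficients and locally bounded lower-order coefficients. An $H^2_{\rm loc}$ solution that vanishes on a nonempty open set vanishes identically.

Thus $e^Hu_0=U(0)=0$. It follows that $e^{zH}u_0=0$ for $\operatorname{Re}z\ge1$, and by analyticity for $\operatorname{Re}z>0$. Letting $z\to0$ gives $u_0=0$. ∎

### 6.3. Proof of Theorem 3

**Case (a) implies (M).** Let $H=L+V_1$ and $u^\epsilon=e^{\epsilon H}u$. Then
$$Pu^\epsilon=iV_1u^\epsilon+ie^{\epsilon H}(V_2u),$$
$$u^\epsilon(t)=e^{(\epsilon+it)H}u(0)+i\int_0^te^{(\epsilon+i(t-s))H}(V_2u)(s)\,ds.$$
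For every $N$ we have $r^Nu(0)\in L^2$ and $r^NV_2u\in L^\infty_tL^2_x$. By part 1 of Lemma 10, $u^\epsilon$ satisfies (M).

Apply Proposition 7 to $u^\epsilon$ with the weight $\phi_n$ from (3.11), for a fixed large $n$. Since $e^{\phi_n}\asymp r^{2n}$, part 2 of Lemma 10 bounds the right side of (3.8) uniformly in $\epsilon$. As $u^\epsilon\to u$ in $L^2_{t,x}$, weak lower semicontinuity gives $[u]_{\phi_n}<\infty$. Since $n$ is arbitrary, (M) holds.

**Case (c) implies (M).** Suppose that $r^su\in L^\infty_tL^2_x$ for some $s\ge0$; this is true for $s=0$. If $\chi_j$ is a smooth cutoff to $|x|\asymp2^j$, then
$$\|\nabla(\chi_ju)\|\le C\|\chi_ju\|^{1-1/k}\|\chi_ju\|_{H^k}^{1/k}\le C2^{-js(1-1/k)}.$$
Taking $k>2s$ gives $r^{s-1/2}Du\in L^\infty_tL^2_x$. For $h=\min(r,\rho)^{s+1/2}$, the equation gives
$$\frac d{dt}\|hu\|^2\le C\|hu\|^2+C\|r^{s-1/2}Du\|^2,$$
uniformly in $\rho$. Hence $r^{s+1/2}u\in L^\infty_tL^2_x$, and (M) follows by induction.

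**Conclusion in all three cases.** By Proposition 9, $u=0$ on $J'\times\{r\ge R_2\}$. Choose a nondegenerate compact interval $J''\subset\operatorname{int}J'$. Choose $\eta$ and $\psi$ as in the proof of Proposition 9, now for the pair $J''\subset J'$.

The manifold is complete, since $r$ is proper and Lipschitz. So any two points are joined by a geodesic, and a critical point of $\Psi$ must be its unique global minimum.

Let $\inf\Psi<b'<b$ and $\Omega=\{\Psi>b',\ r<R_2+1\}$. On the compact set $\overline\Omega$ we have $\nabla^2\Psi\ge cg$ and $|\nabla\Psi|\ge c$. Choose $C_1\geq0$ with $\Psi-b\le C_1$ on $\Omega$, and put
$$\phi=\lambda\big(\Psi-b-C_1\psi(t)\big).$$
For $f$ supported in $\Omega$ and large $\lambda$, (3.3) gives
$$\mathcal C(f)\ge\int\Big(c\lambda|Df|^2+(c\lambda^3-C\lambda)|f|^2-C\lambda|f||Df|\Big)\ge c'\lambda^3\|f\|^2.$$

Apply (5.1) to $v=\eta(t)\chi(\Psi)u$, where $\chi$ is supported in $(b',\infty)$ and equals $1$ on $[b,\infty)$. We have $\phi\le0$ on the support of $(P-iV)v$, and $\phi\ge0$ on $J''\times\{\Psi\ge b\}$. Letting $\lambda\to\infty$ shows that $u=0$ on the latter set.

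Letting $b\downarrow\inf\Psi$ gives $u=0$ on $J''\times M$. Duhamel's formula and Gronwall's inequality, forwards and backwards in time, give $u\equiv0$. ∎

## 7. Proof of Theorem 4

It suffices to treat $d=1$. In higher dimensions, take $\prod_ju(t,x_j)$ with the potential $\sum_jV(t,x_j)$.

Write $\mathcal P=i\partial_t+\partial_x^2$. We construct $u$ with $|\mathcal Pu|\le C|u|$. We then set $V=-\mathcal Pu/u$ where $u\ne0$, and $V=0$ elsewhere. The construction glues two free solutions and corrects the error at the zeros, in the spirit of classical non-uniqueness examples such as Meshkov's [11]. Notation in this section is independent of the previous ones.

**Two free solutions.** Let $n=k+2$, and let $\varphi\in C_c^\infty(\mathbb R)$ with $\varphi(0)=1$. For a large $\lambda$, fixed below, define
$$p(t)=e^{it\partial_x^2}\Big[(4\pi i)^{1/2}\frac{x_+^{n-1}}{(n-1)!}\,e^{-\lambda x}\varphi(x)\Big],\qquad q(t,x)=\overline{p(1-t,x)}.$$
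Then $\mathcal Pp=\mathcal Pq=0$, and $p(0)$ and $q(1)$ have compact support. Both solutions are continuous in time with values in
$$\Sigma=\{v:x^j\partial_x^lv\in L^2\text{ for }j+l\le n-1\},$$
since the free group is strongly continuous on this space.

Let $t\in I=[\frac13,\frac23]$ and $z=\lambda+ix/(2t)$. Integrating by parts $n$ times in the kernel formula gives
$$p=t^{-1/2}e^{ix^2/4t}z^{-n}(1+\mathcal R),\qquad\mathcal R=\int_0^\infty e^{-zy}\,\partial_y^n\Big[\frac{y^{n-1}}{(n-1)!}\varphi(y)e^{iy^2/4t}\Big]dy.$$
Further integrations by parts give $|\partial_t^j\partial_x^l\mathcal R|\le C_{jl}|z|^{-1-l}$, uniformly in $\lambda\ge1$.

For large $\lambda$, therefore, $p$ and $q$ have no zeros on $I\times\mathbb R$. Taking principal logarithms of the factors $z$ and $1+\mathcal R$, we obtain
$$E:=\frac qp=\exp\Big(-\frac{ix^2}{4t(1-t)}+\ell(t,x)\Big),\qquad|\partial_t^j\partial_x^l\ell|\le C_{jl}(\lambda+|x|)^{-l}.$$
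Moreover $\operatorname{Im}\ell=O(1/\lambda)$ for $|x|\le1$. Put
$$\omega=\frac{E_x}E=-\frac{ix}{2t(1-t)}+\ell_x.$$
On $I$ we have $1\le\frac1{4t(1-t)}\le\frac98<\frac\pi2$. So we can fix $\lambda$ such that
$$\operatorname{Re}E\ge c>0\ \text{ for }|x|\le1,\qquad|\omega|\ge|x|\ \text{ for }|x|\ge\tfrac12.\tag{7.1}$$
Also $|E|\asymp1$ and $|p_x/p|\le C\langle x\rangle$. Since $q=\bar p$ at $t=\frac12$, we have $\big||E|-1\big|\le C|t-\frac12|$.

**Gluing.** Let $\chi_0$ be smooth and nondecreasing, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$, with $\chi_0(0)=\frac12$ and $\chi_0'(0)>0$. For $0<\delta<\frac16$ set
$$\chi(t)=\chi_0\Big(\frac{t-1/2}\delta\Big),\qquad U=(1-\chi)p+\chi q.$$
On the strip $|t-\frac12|\le\delta$ we have $U=pW$ with $W=1-\chi+\chi E$, and
$$|W|\ge|1-2\chi|-\big||E|-1\big|\ge(c/\delta-C)\,|t-\tfrac12|.$$
Fix $\delta$ with $c/\delta-C\ge1$. Since $2W=1+E+(2\chi-1)(E-1)$, it follows that
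$$|t-\tfrac12|+|1+E|\le C|W|\quad\text{on the strip}.\tag{7.2}$$

**Correction.** Let $\zeta(x)$ be smooth, equal to $0$ for $|x|\le\frac12$ and to $1$ for $|x|\ge1$. Define
$$h=\frac{2i\chi'(t)\zeta(x)}{\omega^2},\qquad Z=h(1+E),\qquad u=Ue^Z,$$
with $Z=0$ off the strip. Off the strip, $u$ equals $p$ or $q$, so $\mathcal Pu=0$ there.

By (7.1), $|\partial_t^j\partial_x^lh|\le C_{jl}\langle x\rangle^{-2-l}$. Hence
$$|Z_t|\le C,\qquad|\partial_x^lZ|\le C_l\langle x\rangle^{l-2}.$$
On the strip,
$$e^{-Z}\mathcal Pu=\mathcal PU+2U_xZ_x+U(\mathcal PZ+Z_x^2),$$
where
$$\mathcal PU=i\chi'p(E-1),\qquad U_x=\frac{p_x}pU+p\chi\omega E,\qquad Z_x=h_x(1+E)+h\omega E.$$
Substituting and using (7.2), we find
$$\frac{e^{-Z}\mathcal Pu}p=i\chi'\big(E-1+4\chi\zeta E^2\big)+O(|W|).$$

For $|x|\le1$, the bracket is bounded and $|W|\ge c$ by (7.1). For $|x|\ge1$, the bracket is a polynomial in $(E,\chi)$ that vanishes at $(-1,\frac12)$, so it is $O(|W|)$ by (7.2). Since $Z$ is bounded, $|\mathcal Pu|\le C|u|$ everywhere.

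Finally, $u$ is smooth on $I\times\mathbb R$, and $|\partial_x^lu|\le C_l\langle x\rangle^{l-n}$ there. Thus $u\in C([0,1];\Sigma)$, which gives the stated regularity and moments. The endpoint values $u(0)=p(0)\ne0$ and $u(1)=q(1)$ have compact support. ∎
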